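\documentclass{amsart}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\bbP}{\mathbb{P}}
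\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\one}{{\bf 1}}
\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\NChow}{\mathrm{NChow}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\Nat}{\mathsf{Nat}}
\newcommand{\Tr}{\mathsf{Tr}}
\newcommand{\Gl}{\mathsf{Gl}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathsf{op}}
\newcommand{\fin}{\mathsf{fin}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\colim}{colim}
\newcommand{\too}{\longrightarrow}
\newcommand{\hpi}{\widehat{\pi}}
\newcommand{\hsi}{\widehat{\sigma}}
\newcommand{\tA}{\widetilde{\cA}}
\newcommand{\ie}{\textsl{i.e.}\ }

\begin{document}

\title[Dualizable motives and smooth compactifications]{Dualizable motives and smooth compactifications via non-commutative shells}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14A22, 18G35, 19D55, 19E08}
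\keywords{Non-commutative motives, smooth and proper dg categories, bivariant $K$-theory, categorical compactifications}

\begin{abstract}
There are two natural notions of finiteness for a non-commutative motive. It may be dualizable, or it may be built from smooth and proper dg categories. We prove that they agree over every commutative ring, in the strongest form: every dualizable localizing motive is a direct summand of the motive of a single smooth and proper dg category. The proof is a non-commutative version of Kato's construction of compact complex manifolds from spherical shells. We develop two consequences: (1) the category of non-commutative Chow motives, which is defined using only Grothendieck groups of bimodules, is the category of compact objects in the target of the universal localizing invariant; (2) a dg category of finite type has a smooth compactification if and only if the class of its diagonal factors through a dualizable motive.
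\end{abstract}

\maketitle

\section{Introduction}

The theory of non-commutative motives explains the constructions of algebraic $K$-theory by universal properties. In \cite{Tab}, Tabuada carried this out for products, Chern characters and finite coefficients. He also proposed a universal category of motives as the correct higher version of Kassel's bivariant $K$-theory \cite{Kassel}, whose morphisms are Grothendieck groups of bimodules.

A second approach, due to Kontsevich \cite{Kont}, stays close to Kassel's and to Grothendieck's. It starts from the {\em smooth and proper} dg categories and takes $K$-theory classes of bimodules as correspondences. This gives the {\em non-commutative Chow motives} and, after adding cones, the {\em non-commutative mixed motives}. Cisinski and Tabuada \cite{CT1} showed that these embed in the universal category, where they are dualizable.

The universal category is now much better understood. Ramzi--Sosnilo--Winges \cite{RSW} showed that every motive comes from a category. Efimov \cite{Ef-rig} proved that the category of motives is rigid, so that its compact and its dualizable objects coincide. Efimov \cite{Ef-rig} and Ramzi \cite{Ramzi} showed that it need not be generated by these objects. To the best of our knowledge, the dualizable objects themselves had not been identified.

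\vspace{0.2cm}

\noindent\textbf{Question: }\textit{Does every dualizable motive come from smooth and proper dg categories\,?}

\vspace{0.2cm}

In this article we show that it does. Dualizability is only a set of identities between $K$-theory classes, whereas smoothness and properness are conditions on an actual category. Our main task is therefore to construct smooth and proper dg categories from $K$-theoretic data.

\subsection*{Non-commutative motives}
Fix a commutative ring $k$. A functor from dg categories to a stable presentable $\infty$-category is a {\em localizing invariant} if it inverts derived Morita equivalences, preserves filtered colimits, and sends exact sequences to cofiber sequences. We write
$$\cU:\mathsf{dgcat}\too\Mot$$
for the universal one; it is the localizing analogue of the additive invariant used in \cite{Tab}. We need the following facts from \cite{BGT,CT,CT1,HSS}. The functor $\cU$ is symmetric monoidal, the unit $\one=\cU(k)$ is compact, and
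\begin{equation}\label{eq:corep}
\bbR\Hom(\one,\cU(\cA))\simeq K(\cA)
\end{equation}
is non-connective $K$-theory. If $\cA$ is smooth and proper, then $\cU(\cA)$ is dualizable with dual $\cU(\cA^\op)$. In that case $\Hom(\cU(\cA),\cU(\cB))=K_0(\cA^\op\otimes\cB)$, and composition is the tensor product of bimodules.

\section{Statement of results}

\subsection*{Dualizable motives}
\begin{theorem}\label{thm:1}
For an object $M$ of $\Mot$ the following conditions are equivalent:
\begin{itemize}
\item[(i)] $M$ is compact;
\item[(ii)] $M$ is dualizable;
\item[(iii)] $M$ is a direct summand of $\cU(\cH)$ for a smooth and proper dg category $\cH$.
\end{itemize}
\end{theorem}

The implications (iii)$\Rightarrow$(ii)$\Rightarrow$(i) are formal, and (i)$\Rightarrow$(ii) was proved by Efimov \cite{Ef-rig}. We prove (i)$\Rightarrow$(iii) directly, without using rigidity. We do not determine which motives are of the form $\cU(\cH)$ before passing to summands.

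Compact motives are easy to produce with no smooth and proper category in sight. An endomorphism $f$ of a motive $N$ is of {\em trace class} if it is the composite $N\to N\otimes N'\otimes N\to N$ defined by some maps $\one\to N'\otimes N$ and $N\otimes N'\to\one$. An example is the map induced by an endomorphism of a smooth dg algebra which factors through a proper one.

\begin{corollary}\label{cor:fred}
Let $f$ be a trace class endomorphism of an arbitrary motive. Then the cone of $\id-f$ is a direct summand of the motive of a smooth and proper dg category.
\end{corollary}

\subsection*{Bivariant picture}
Let $\NChow$ be the category of non-commutative Chow motives. It is the idempotent completion of the category whose objects are the smooth and proper dg categories and whose morphisms are the groups $K_0(\cA^\op\otimes\cB)$.

\begin{corollary}\label{cor:chow}
The functor $\cU$ induces a symmetric monoidal equivalence between $\NChow$ and the homotopy category of compact objects of $\Mot$. Every invariant of the form $\bbR\Hom(M,\cU(-))$, with $M$ compact, is a natural direct summand of $K(\cH\otimes-)$ for a smooth and proper dg category $\cH$.
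\end{corollary}

This characterizes Kontsevich's categories by a universal property. It also shows that, on compact objects, passing from Grothendieck groups of bimodules to the universal bivariant theory adds nothing. The second assertion applies in particular to the shifted Moore objects of $\one$, which co-represent $K$-theory with finite coefficients; compare \cite{Tab}.

\subsection*{Smooth compactifications}
A {\em smooth compactification} of a dg category $\cC$ is a localization $\cP\to\cC$ with $\cP$ smooth and proper (see \S\ref{sub:loc}). A dg category is of {\em finite type} if it is Morita equivalent to a homotopy retract of a finite cell dg algebra \cite{TV}. Kontsevich asked whether every dg category of finite type has a smooth compactification, and Efimov \cite{Ef-deg} found a counterexample. The next two results locate the obstruction.

\begin{theorem}\label{thm:2}
Let $\cP\to\cC$ be a smooth compactification and $g:M\to\cU(\cC)$ a map with $M$ compact. Then $\cP\to\cC$ factors through a smooth compactification $\cP'\to\cC$ such that $g$ lifts to $\cU(\cP')$.
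\end{theorem}

\begin{theorem}\label{thm:3}
A dg category $\cB$ of finite type has a smooth compactification if and only if the class of its diagonal bimodule
$$\one\too\cU(\cB^\op)\otimes\cU(\cB)$$
factors through $\cU(\cB^\op)\otimes M$ for some map $M\to\cU(\cB)$ with $M$ dualizable. In particular, it has one whenever $\cU(\cB)$ is dualizable.
\end{theorem}

The idea that the class of the diagonal controls this problem is Efimov's \cite{Ef-Wall}, who treated it as a Wall finiteness obstruction. Theorem~\ref{thm:3} is a motivic criterion of the same kind.

\subsection*{The construction}
Kato \cite{Kato} built compact complex manifolds as follows. Blow up a ball, embed a small copy of the ball in the blow-up, remove this copy, and glue the two boundaries of the resulting shell. In \S\ref{sec:shell} we show that the same recipe, applied to suitable pairs of localizations, gives smooth and proper dg categories. In \S\ref{sec:compact} we express a compact motive as the image of a trace class endofunctor of a smooth dg category, which plays the role of the contraction of the ball. In \S\ref{sec:datum}, the longest step, we realize this endofunctor by a blow-up followed by an embedding.

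\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
Dg categories are small and are taken up to derived Morita equivalence. We identify a dg category $\cA$ with the $k$-linear stable $\infty$-category of compact objects in its category of modules $\cD(\cA)$. All constructions are derived, and $\Hom$ between modules denotes the mapping complex. A functor $f:\cA\to\cB$ induces colimit preserving adjoint functors $f^\ast\dashv f_\ast$; we often write $f$ for $f^\ast$.

A {\em bimodule} is a colimit preserving $k$-linear functor $\cD(\cA)\to\cD(\cB)$, \ie an object of $\cD(\cA^\op\otimes\cB)$. We write $\Nat$ for mapping complexes of bimodules, and call a bimodule {\em perfect} if it is compact. Extension of scalars preserves compact objects, so
\begin{equation}\label{eq:perf}
\Phi\text{ perfect}\quad\Longrightarrow\quad f^\ast\Phi g_\ast\text{ perfect}.
\end{equation}
The category $\cA$ is {\em smooth} if $\id$ is perfect, and {\em proper} if its mapping complexes are perfect over $k$.

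A module $z$ is {\em finite} if $\Hom(x,z)$ is perfect for all $x\in\cA$. If $\cA$ is smooth, finite modules are compact, and form a thick subcategory $\cA^\fin\subset\cA$. A finite object $z\in\cA$ is {\em bi-finite} if moreover $\Hom(z,x)$ is perfect for all $x\in\cA$.

Let $\cB$ be smooth and let $\cB^\vee\subset\cB^\op$ be the category of functors $\cB\to k$. A functor $F:\cB\to\cC$ is of {\em trace class} if it lies in $\cB^\vee\otimes\cC$. This means that it is in the thick subcategory generated by the functors $\ell(-)\otimes c$ with $\ell\in\cB^\vee$ and $c\in\cC$. Passing to right adjoints,
\begin{equation}\label{eq:right}
F_\ast\text{ is in the thick subcategory generated by the }\Hom(c,-)\otimes z,\quad z\in\cB^\fin.
\end{equation}

\subsection{Localizations}\label{sub:loc}
A {\em localization} is a quotient functor $\cA\to\cA/\cK$ by a thick subcategory, the target being idempotent completed. Then $\cD(\cA/\cK)$ is the right orthogonal $\cK^\perp\subset\cD(\cA)$, whose objects are called {\em local}. We write $\langle\cK\rangle$ for the localizing subcategory generated by $\cK$, and $\Gamma_\cK$ for the colocalization onto it. Localizations are stable under composition, tensor products and opposites, and they preserve smoothness by \eqref{eq:perf}. We use two standard facts.
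\begin{itemize}
\item An object of $\cA/\cK$ lifts to $\cA$ if and only if its class lifts to $K_0(\cA)$ \cite{Thomason}. In particular $x\oplus x[1]$ always lifts.
\item Let $\cA_1\to\cA_{12}\leftarrow\cA_2$ be localizations. Then the projections from their pullback are localizations, and both $\cD$ and $\cU$ preserve this pullback; see \cite{Tamme} and \cite[Appendix~A]{CDH}.
\end{itemize}

\subsection{Gluing}\label{sub:glue}
For a bimodule $N:\cD(\cA_1)\to\cD(\cA_2)$, let $\Gl(N)$ be the dg category whose modules are the triples $y=(y_1,y_2,Ny_1\to y_2)$. We have
\begin{equation}\label{eq:hom}
\Hom(y,y')=\fib\big(\Hom(y_1,y_1')\oplus\Hom(y_2,y_2')\to\Hom(Ny_1,y_2')\big).
\end{equation}
It is generated by the objects $L(x)=(x,Nx,\id)$ with $x\in\cA_1$, and $(0,x)$ with $x\in\cA_2$. These co-represent $\Hom(x,y_1)$ and $\Hom(x,y_2)$. If $N$ is perfect and the $\cA_i$ are smooth, so is $\Gl(N)$ \cite{LS}; if the $\cA_i$ are also proper, so is $\Gl(N)$. Localizations $\lambda_i$ of the $\cA_i$ induce a localization
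$$\Gl(N)\too\Gl(\lambda_2^\ast N\lambda_{1\ast}),$$
with kernel generated by $L(\ker\lambda_1)$ and $(0,\ker\lambda_2)$. Indeed, a triple is right orthogonal to these objects exactly when $y_1$ and $y_2$ are local.

\subsection{The inverse dualizing bimodule}\label{sub:omega}
Let $\Tr(\Phi)$ be the Hochschild homology with coefficients in an endo-bimodule $\Phi$. It is cyclic: $\Tr(\Phi\Psi)\simeq\Tr(\Psi\Phi)$. If $\cA$ is smooth, the inverse dualizing bimodule $\Omega_\cA$ is the perfect bimodule characterized by $\Nat(\Omega_\cA,\Phi)\simeq\Tr(\Phi)$. Taking $\Phi=\Hom(-,z)^\vee\otimes y$ gives natural equivalences
\begin{equation}\label{eq:serre}
\Hom(\Omega_\cA z,y)\simeq\Hom(y,z)^\vee\qquad z\in\cA^\fin,\ y\in\cA.
\end{equation}
For a localization $\lambda:\cA\to\cB$ we have $\Tr(\lambda_\ast\Phi\lambda^\ast)=\Tr(\Phi)$, and hence $\lambda^\ast\Omega_\cA\lambda_\ast\simeq\Omega_\cB$.

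We call $\cB$ {\em Calabi--Yau} of dimension $d$ if it is smooth and equipped with an equivalence $\omega_\cB:\Omega_\cB[d]\to\id$. We regard $\omega_\cB$ as a class in $\Tr(\id)[-d]$. It identifies $\Nat(\id,\Phi)$ with $\Tr(\Phi)[-d]$ via $\xi\mapsto\xi_\ast\omega_\cB$. By \eqref{eq:serre}, finite objects of $\cB$ are bi-finite, and every $\ell\in\cB^\vee$ is co-represented by a finite object. Keller \cite[Theorem~4.8]{Keller} proved that for every smooth $\cC$ and every $n$ the tensor category $\Pi(\cC)=T_\cC(\Omega_\cC[n-1])$ is Calabi--Yau of dimension $n$.

\section{Constructions of localizations}\label{sec:constr}

\subsection{Compactifications}
Given a smooth compactification $\cP\to\cC$, we say that a perfect endo-bimodule of $\cC$ {\em lifts} if its class comes from $K_0(\cP^\op\otimes\cP)$. By \S\ref{sub:omega}, $\id$ and $\Omega_\cC$ lift.

\begin{lemma}\label{lem:comp}
Let $N$ be a perfect bimodule which lifts, and let $\upsilon:\id\to N$ be a map. The modules $V\in\cD(\cC)$ equipped with a retraction of $\upsilon:V\to NV$ are the modules over a dg category $\cC\{N\}$. The forgetful functor is $j_\ast$ for a functor $j:\cC\to\cC\{N\}$. There is a smooth compactification $\cP'\to\cC\{N\}$ and a functor $\cP\to\cP'$ lifting $j$.
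\end{lemma}
\begin{proof}
Such modules are the modules over $\Gl(N)$ for which $y_1\to Ny_1\to y_2$ is invertible. They form the right orthogonal of the cones of $\upsilon:(0,x)\to L(x)$, $x\in\cC$. So $\cC\{N\}$ is a localization of $\Gl(N)$. Lift $N$ to a perfect bimodule $\overline N$ on $\cP$. Take $\cP'=\Gl(\overline N)$ and the functor $p\mapsto(0,p)$.
\end{proof}

\begin{example}{(Tensor categories)}\label{ex:tensor}
For $N=\id\oplus Q$ we obtain $T_\cC(Q)$, whose modules are the pairs $(V,QV\to V)$. So $T_\cC(Q)$ has a smooth compactification whenever $Q$ lifts. This applies to $\Pi(\cC)$.
\end{example}

\begin{example}{(Finite cell algebras)}\label{ex:cell}
Let $\cC$ be a dg algebra $R$, and assume that the object $R$ lifts to $\cP$. A cycle $a\in R$ defines a map from a shift of the free bimodule to $\id$; let $N$ be its cone. Then $\cC\{N\}$ is obtained by attaching a cell which kills $a$. By induction, every finite cell dg algebra has a smooth compactification to which the free module lifts. This is due to Efimov \cite{Ef-Wall}.
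\end{example}

\subsection{Extending a functor to a localization}\label{sub:theta}
Let $\cB$ be smooth, let $\cP\to\cC$ be a smooth compactification, and let $F:\cB\to\cC$ be of trace class. Put $G=F_\ast$. Let $\eta:E\to FG$ be a map of perfect bimodules whose cone $Q$ lifts.

Put $\cC_1=T_\cC(Q[-2])$, with $j:\cC\to\cC_1$ and the smooth compactification $\cP_1$ of Example~\ref{ex:tensor}. A $\cC_1$-module $Y$ consists of a $\cC$-module $V$, a map $\theta:GV\to GV[2]$, and a null-homotopy of the composite $EV\to FGV\to V[2]$. The functor $Y\mapsto\fib(\theta)$ is right adjoint to a functor
$$N=\cone(jF[-2]\to jF):\cB\too\cC_1.$$
The class of $N$ in $K_0(\cB^\vee\otimes\cC_1)$ is zero. Hence $N$ lifts to a trace class functor $\overline N:\cB\to\cP_1$. We set
$$\cA:=\Gl(\overline N).$$
This is a smooth category, and it has $\Gl(N)$ as a localization.

A module over $\Gl(N)$ is a triple $(X,Y,X\to\fib(\theta))$. Consider those for which the composite $X\to\fib(\theta)\to GV$ is invertible. They form the right orthogonal of the compact objects
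$$c(X)=\cone\big((0,jFX)\to L(X)\big),\qquad X\in\cB.$$
For such a module the third datum is a null-homotopy of $\theta$, which cancels $\theta$. What remains is $V$ together with a null-homotopy of the zero map $EV\to V[2]$, \ie a map $EV[-1]\to V$. We have therefore obtained a localization
\begin{equation}\label{eq:sigma}
\sigma:\cA\too T_\cC(E[-1]).
\end{equation}
Let $i:\cC\to T_\cC(E[-1])$ be the canonical functor. By comparing right adjoints, $\sigma L\simeq iF$, and $\cP\to\cP_1\to\cA\to T_\cC(E[-1])$ is the composite of $\cP\to\cC$ with $i$.

\begin{lemma}\label{lem:support}
Let $y\in\cD(\cA)$ with $y_1\in\langle\cB^\fin\rangle$. If $y$ is right orthogonal to $\ker\sigma\cap\cA^\fin$, then it is $\sigma$-local.
\end{lemma}
\begin{proof}
An object of $\cA$ is finite as soon as its first component is. So $y$ is orthogonal to $(0,\ker(\cP_1\to\cC_1))$, and is a $\Gl(N)$-module. For $z\in\cB^\fin$, a lift to $\cA$ of $c(z)\oplus c(z)[1]$ is finite and lies in $\ker\sigma$. Hence $\fib(y_1\to GV)$ is right orthogonal to $\cB^\fin$. By \eqref{eq:right} it also lies in $\langle\cB^\fin\rangle$, so it vanishes.
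\end{proof}

\section{Compact motives}\label{sec:compact}

The first result is a weak form of the main theorem of \cite{RSW}. We include their argument in the form that we need.

\begin{proposition}\label{prop:retract}
If $M$ is compact, then $M[n]$ is a retract of $\cU(\cC)$ for some $n\geq0$ and some dg category $\cC$.
\end{proposition}
\begin{proof}
By construction $\Mot$ is a localization of the category of presheaves of spectra on compact dg categories. Every such presheaf $X$ is the colimit of the $\Sigma^{-n}\Sigma^\infty\Omega^\infty\Sigma^nX$. Moreover $\Sigma^\infty Y$ is a retract of $\Sigma^\infty_+Y$, and every presheaf of spaces is a colimit of representables, indexed by a poset \cite[4.2.3.15]{HTT}. By compactness, some $M[n]$ is a retract of $\colim_{I}\cU(\cC_i)$ for a diagram indexed by a finite poset $I$.

Every functor $f:\cA\to\cB$ factors as a fully faithful functor followed by a $\cU$-equivalence. Indeed, take the category of triples $(x,y,f^\ast x\to y)$ with $x\in\cD(\cA)$ $\omega_1$-compact and $y\in\cB$. It receives $\cA$ fully faithfully. Its projection to $\cB$ is a $\cU$-equivalence, by additivity and the Eilenberg swindle.

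Use this inductively to replace the diagram by a $\cU$-equivalent one whose latching functors are fully faithful. A pushout of a fully faithful functor is fully faithful with the same quotient, so $\cU$ preserves such pushouts. By induction on the downward closed subsets of $I$, $\cU$ preserves the colimit of the new diagram.
\end{proof}

The passage to a proper category in the next proof is a variant of Efimov's nuclear resolutions \cite{Ef-rig}.

\begin{proposition}\label{prop:trace}
Let $M$ be a compact retract of the motive of a dg category. Then there are a finite cell dg algebra $R$ and maps $m:M\to\cU(R)$ and $r:\cU(R)\to M$ with $rm=\id$, with the following property. For every map $g:M\to\cU(\cC)$, the composite $gr$ is induced by a trace class functor $R\to\cC$.
\end{proposition}
\begin{proof}
A dg category is the filtered colimit of its subcategories generated by one object, and a dg algebra is a filtered colimit of finite cell ones. So $M$ is a retract of $\cU(R')$ with $R'$ finite cell. Let $\cP\to R'$ be a smooth compactification.

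The boundary map at $t=0$, followed by forgetting $t$, is a map $\cU(k[t^{\pm1}])\to\one[1]$. It vanishes on $\cU(\bbP^1)$ and is split by the class of $t$ in $K_1$. Hence $M[1]$ is a retract of $\cU(R'[t^{\pm1}])$, by a retraction which vanishes on $\cU(\cP\otimes\bbP^1)$. This retraction factors through $\cU(\cK)[1]$, where $\cK$ is the kernel of $\cP\otimes\bbP^1\to R'[t^{\pm1}]$. So $M$ is a retract of $\cU(\cK)$. Since $\cK$ is proper, $M$ is a retract of $\cU(S)$ for a proper dg algebra $S$, say with retraction $r_0$.

Write $S$ as a filtered colimit of finite cell algebras. We obtain $f:R\to S$ and $m:M\to\cU(R)$ such that $r:=r_0\,\cU(f)$ satisfies $rm=\id$. The $R$-$S$-bimodule $S$ is a retract of $S\otimes_RS$. As $R$ is smooth, the latter is in the thick subcategory generated by $S\otimes S$. So $f$ is an object of $R^\vee\otimes S$.

By \eqref{eq:corep}, $\id\otimes gr_0$ carries the class of $f$ to a class in $K_0(R^\vee\otimes\cC)$. Represent it by an object $f'$. The map induced by a trace class functor is recovered from its class using the evaluation $R\otimes R^\vee\to k$. Hence $\cU(f')=gr_0\,\cU(f)=gr$.
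\end{proof}

\section{Non-commutative shells}\label{sec:shell}

\begin{definition}\label{def:kato}
A {\em Kato datum} consists of a smooth dg category $\cX$, two localizations $\pi,\sigma:\cX\to\cB$, and a thick subcategory $\cZ\subset\cB$ of bi-finite objects. Writing $\cY=\pi^{-1}(\cZ)$ and $\cK=\ker\sigma$, we require the following.
\begin{itemize}
\item[(K1)] The category $\ker\pi$ is smooth, and its objects are bi-finite in $\cX$.
\item[(K2)] For every $W\in\cD(\cB)$, the module $\pi^\ast\sigma_\ast W$ is in the thick subcategory generated by the $H\otimes z$ with $H\in\cD(k)$ and $z\in\cZ$. Moreover $\sigma^\ast\pi_\ast$ vanishes on $\cZ^\perp$.
\item[(K3)] $\Hom(\sigma_\ast z,x)=0$ for all $z\in\cZ$ and $x\in\cK$.
\item[(K4)] A module in $\langle\cY\rangle$ which is right orthogonal to $\cK\cap\cY$ is right orthogonal to $\cK$.
\end{itemize}
\end{definition}

Informally, $\cB$ is a ball, $\pi$ is a blow-down, and $\sigma$ is restriction to a small ball inside the blow-up. By (K2), $\pi$ contracts the small ball into the compact core $\cZ$.

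By (K1), $\ker\pi$ is smooth, proper and admissible. So $\pi_\ast$ preserves compact objects, and $\pi$ has a left adjoint $\pi_!:\cB\to\cX$. The objects of $\cY$ are finite, since $\cY$ is generated by $\ker\pi$ and $\pi_\ast\cZ$. The objects of $\cZ':=\sigma_\ast\cZ$ are finite, hence compact, and they lie in $\cY$ by (K2). We define the {\em shell} and the {\em collar} by
$$\cS=\cX/\cZ',\qquad\cT=\cB/\cZ.$$
The functors $\sigma$ and $\pi$ induce localizations $a,b:\cS\to\cT$. Let $\cH$ be the pullback of
\begin{equation}\label{eq:H}
\cS\xrightarrow{(a,b)}\cT\times\cT\xleftarrow{(b,a)}\cS.
\end{equation}

\begin{theorem}\label{thm:shell}
The functors in \eqref{eq:H} are localizations, and $\cH$ is smooth and proper.
\end{theorem}
\begin{proof}
By (K3) we have
\begin{equation}\label{eq:gamma}
\Gamma_{\cZ'}\simeq\sigma_\ast\Gamma_\cZ\sigma^\ast,
\end{equation}
because the fiber of $y\to\sigma_\ast\sigma^\ast y$ lies in $\langle\cK\rangle$.

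{\em Localizations.} Inside $\cD(\cX)$, the images of $a_\ast$ and $b_\ast$ are $\sigma_\ast(\cZ^\perp)$ and $\pi_\ast(\cZ^\perp)$. By (K2), $b^\ast a_\ast=0=a^\ast b_\ast$, so these images are mutually orthogonal. Both are right orthogonal to $\cZ'$ and to $\cK\cap\cY$.

Conversely, let $y$ be right orthogonal to $\cZ'$ and $\cK\cap\cY$. So is $\Gamma_\cY y$, since both subcategories lie in $\cY$. By (K4), $\Gamma_\cY y$ lies in $\sigma_\ast(\cZ^\perp)$. The cone of $\Gamma_\cY y\to y$ lies in $\pi_\ast(\cZ^\perp)$. Thus $\cT\times\cT$ is the quotient of $\cS$ by the image of $\cK\cap\cY$.

{\em Smoothness.} Let $p_1,p_2:\cH\to\cS$ be the projections. By \S\ref{sub:loc}, applied to $\cH$ and $\cH^\op$, the category $\cD(\cH^\op\otimes\cH)$ is a finite limit. Its terms are four copies of $\cD(\cS^\op\otimes\cS)$ and localizations of these. It therefore suffices to show that the four bimodules $p_j^\ast p_{i\ast}$ are perfect.

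For $i=j$ this is the smoothness of $\cS$. For $i\neq j$ the bimodule is $b_\ast a^\ast\oplus a_\ast b^\ast$. Let $q:\cX\to\cS$ be the quotient. By \eqref{eq:gamma}, $\sigma^\ast q_\ast$ takes values in $\cZ^\perp$. Moreover $q^\ast\sigma_\ast$ kills $\langle\cZ\rangle$. Hence
$$b_\ast a^\ast\simeq q^\ast\pi_\ast\sigma^\ast q_\ast,\qquad a_\ast b^\ast\simeq q^\ast\sigma_\ast\pi^\ast q_\ast.$$
Both are perfect by \eqref{eq:perf}, because $\cX$ is smooth, $\pi_\ast$ preserves compact objects, and $\pi^\ast$ is the right adjoint of $\pi_!$.

{\em Properness.} The argument is modeled on the Cartan--Serre finiteness theorem. We work in the Verdier quotient of $\cD(k)$ by the perfect complexes, where the zero objects are exactly the perfect complexes. For $x,y\in\cX$ and $V,W\in\cB$ there are cofiber sequences
\begin{align}
\Hom_\cX(x,y)&\too\Hom_\cS(x,y)\too\Hom_\cX(x,\Gamma_{\cZ'}y)[1],\label{eq:seqS}\\
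\Hom_\cB(V,W)&\too\Hom_\cT(V,W)\too\Hom_\cB(V,\Gamma_\cZ W)[1].\label{eq:seqT}
\end{align}
Since $\cZ$ consists of bi-finite objects, \eqref{eq:seqT} is functorial, modulo perfect complexes, for morphisms in $\cT$. Both $\sigma$ and $\pi$ induce maps from \eqref{eq:seqS} to \eqref{eq:seqT}. We claim that:
\begin{itemize}
\item $\sigma$ is zero on the first term and invertible on the third;
\item $\pi$ is invertible on the first term and zero on the third.
\end{itemize}

The two invertibility statements follow from \eqref{eq:gamma} and (K1). Next, $\sigma_\ast\sigma^\ast y$ lies in $\langle\cY\rangle$. So $y\to\sigma_\ast\sigma^\ast y$ factors through some $y'\in\cY$, and $\Hom(x,y')$ is perfect. This proves the first vanishing.

For the second it suffices to show that $\pi^\ast\Gamma_{\cZ'}y\to\pi y$ factors through an object of $\cZ$. Consider the modules $V$ such that every map from $V$ to an object of $\cB$ factors through $\cZ$. They include each $H\otimes z$, since a map $H\otimes z\to W$ factors through $\Hom(z,W)\otimes z$. They are closed under shifts and retracts. They are also closed under extensions $V_1\to V\to V_2$. Indeed, given $V\to W$, factor $V_1\to W$ through $z_1\in\cZ$, and factor the induced map $V_2\to W/z_1$ through $z_2\in\cZ$. Then $V\to W$ factors through $W\times_{W/z_1}z_2\in\cZ$. Now (K2) and \eqref{eq:gamma} prove the claim.

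Finally, take two objects of $\cH$. After adding their shifts, we may assume that their components lift to objects $x_1,x_2$ and $y_1,y_2$ of $\cX$. Their mapping complex is the fiber of
$$\begin{pmatrix}a&-b\\-b&a\end{pmatrix}:\bigoplus_{i=1,2}\Hom_\cS(x_i,y_i)\too\bigoplus_{i=1,2}\Hom_\cT(ax_i,ay_i),$$
where $b$ is followed by the gluing isomorphisms in $\cT$. This extends to a map from the sum of two sequences \eqref{eq:seqS} to the sum of two sequences \eqref{eq:seqT}. On the first terms it is antidiagonal and invertible. On the third terms it is diagonal and invertible. So it is invertible modulo perfect complexes, and its fiber is perfect.
\end{proof}

\section{Construction of a Kato datum}\label{sec:datum}

Let $\cC$ be a Calabi--Yau category of dimension $n$ with a smooth compactification. Let $F_0:\cC\to\cC$ be a trace class functor whose image generates $\cC$. Put $\cB=\cC[t]$, with $t$ of degree $0$. It is Calabi--Yau of dimension $d=n+1$, with $\omega_\cB=\omega_\cC\otimes dt$. Let $i:\cC\to\cB$ be the canonical functor and $u=i_\ast$. Let $F:\cB\to\cC$ be evaluation at $t=0$ followed by $F_0$, and put $G=F_\ast$.

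For $V\in\cD(\cB)$ we write $V[s]$ for the induced $\cB[s]$-module, and $V_0$ for $V$ with $s$ acting by zero. Let $\cZ\subset\cB[s]$ be the thick subcategory generated by the $z_0$ with $z\in\cB^\fin$. Its objects are bi-finite.

\begin{proposition}\label{prop:datum}
There are a Kato datum $\hpi,\hsi:\cX\to\cB[s]$ with core $\cZ$ and a functor $\Lambda:\cB\to\cX$ such that $\hpi\Lambda\simeq(-)[s]$ and $\hsi\Lambda\simeq(iF-)[s]$.
\end{proposition}

The proof occupies this section. The construction of \S\ref{sub:theta} gives two localizations onto $\cB$, but they need not satisfy (K3). We repair this by passing to a $\bbP^1$-bundle twisted by the inverse dualizing bimodule. The choice of $\eta$ below ensures that the added direction is contracted as well.

\subsection{First step}
The unit $\id\to GF$ carries $\omega_\cB$ to a class in $\Tr(GF)[-d]=\Tr(FG)[-d]$. Let
$$\eta:\id_\cC[1]\too FG$$
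be the map for which $\eta_\ast\omega_\cC$ is this class. We have $FG\simeq F_0(\id\oplus\id[1])F_{0\ast}$, which has class zero. So the cone $Q$ of $\eta$ lifts, and \S\ref{sub:theta} applies with $E=\id[1]$. It gives $\cA=\Gl(\overline N)$ and a localization $\sigma:\cA\to\cC[t]=\cB$.

Let $\iota:\cP_1\to\cA$ be $p\mapsto(0,p)$, and let $\pi:\cA\to\cB$ be the localization $y\mapsto y_1$, with kernel $\iota\cP_1$. There are adjunctions $\pi_!\dashv\pi^\ast\dashv\pi_\ast\dashv\pi^!$, where
$$\pi_!X=(X,\overline NX),\qquad\pi_\ast X=(X,0),\qquad\pi^!y=\fib(y_1\to\overline N_\ast y_2).$$
For $y=\sigma_\ast V$ the map $y_1\to\overline N_\ast y_2$ is the inclusion $GuV\to GuV\oplus GuV[1]$. Hence
\begin{equation}\label{eq:FF}
\pi^\ast\sigma_\ast\simeq Gu\simeq\pi^!\sigma_\ast,\qquad\sigma^\ast\pi_!\simeq iF\simeq\sigma^\ast\pi_\ast.
\end{equation}
Put $\Omega=\Omega_\cA[d]$.

\begin{lemma}\label{lem:invert}
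The bimodule $\Omega$ is an auto-equivalence of $\cA$ which preserves finite objects. Moreover $\Omega\pi_\ast\simeq\pi_!$ and $\pi^\ast\Omega\simeq\pi^!$.
\end{lemma}
\begin{proof}
For every bimodule $\Psi$ we have
\begin{equation}\label{eq:mate}
\Nat(\Omega\pi_\ast,\Psi)=\Nat(\Omega,\Psi\pi^\ast)=\Tr(\pi^\ast\Psi)[-d]=\Nat(\id,\pi^\ast\Psi)=\Nat(\pi_!,\Psi).
\end{equation}
So $\Omega\pi_\ast\simeq\pi_!$.

The left adjoint of $\iota$ is $\iota^L y=\cone(\overline Ny_1\to y_2)$. Since $\overline N$ is of trace class, $\cP_1$ is proper and $\cB$ is Calabi--Yau, $\overline N$ has a left adjoint $\overline N{}^L:\cP_1\to\cB^\fin$. So $\iota^L$ has the left adjoint $\iota'p=\fib(\iota p\to\pi_!\overline N{}^Lp)$, with finite values. The computation \eqref{eq:mate} for $\iota$ gives $\Omega_\cA\iota\simeq\iota'\Omega_{\cP_1}$, and $\Omega_{\cP_1}$ is an auto-equivalence. It follows that $\Omega$ preserves compact objects and finite objects. Its image generates $\cA$, because $\pi^\ast$ and $\iota^L$ are jointly conservative.

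It remains to prove full faithfulness. For finite $y$ and $z$, the map
$$\Hom(y,z)\too\Hom(\Omega y,\Omega z)$$
is invertible: by naturality of \eqref{eq:serre}, applied twice, it is the biduality map. Fix a finite $z$ and let $y\in\cA$ vary. The cone of the map is then a finite module which is right orthogonal to all finite objects, so it is zero. This covers the pairs whose target is in $\iota\cP_1$. The pairs in $\pi_\ast\cB$ are covered by $\Omega\pi_\ast\simeq\pi_!$. Finally, $\Hom(\iota p,\pi_\ast X)$ and $\Hom(\iota'p,\pi_!X)$ both vanish.

The equivalence $\pi^\ast\Omega\simeq\pi^!$ follows by comparing left adjoints.
\end{proof}

For $\lambda\in\{\pi,\sigma\}$, the class $\omega_\cB\in\Tr(\lambda^\ast\lambda_\ast)[-d]=\Tr(\lambda_\ast\lambda^\ast)[-d]$ defines a map
$$c_\lambda:\Omega\too\lambda_\ast\lambda^\ast.$$
By \S\ref{sub:omega} it induces an equivalence $\lambda^\ast\Omega\lambda_\ast\simeq\id$. It also induces maps
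$$\sigma^\ast c_\lambda\pi_\ast:\sigma^\ast\Omega\pi_\ast\too\sigma^\ast\pi_\ast,\qquad\pi^\ast c_\lambda\sigma_\ast:\pi^\ast\Omega\sigma_\ast\too\pi^\ast\sigma_\ast,$$
where we use $\lambda^\ast\lambda_\ast\simeq\id$ to simplify the targets.

\begin{lemma}\label{lem:key}
These two maps are null for $\lambda=\pi$, and invertible for $\lambda=\sigma$.
\end{lemma}
\begin{proof}
By naturality of $c_\lambda$, the second map is obtained from the first by passing to right adjoints. So we only consider the first.

For $\lambda=\pi$ it is $\sigma^\ast$ applied to the canonical map $\pi_!\to\pi_\ast$, up to an automorphism of the source. Computing in $\Gl(N)$, the fiber of $\pi_!X\to\pi_\ast X$ is $(0,NX)$. The composite $(0,jFX)\to(0,NX)\to\pi_!X$ is inverted by $\sigma$. So the map is null.

For $\lambda=\sigma$, call the map $\nu$. Write $F'=\sigma^\ast\pi_\ast$ and $G'=\pi^\ast\sigma_\ast$. Let $\eta':\id=\sigma^\ast\sigma_\ast\to F'G'$ be induced by the unit $\id\to\pi_\ast\pi^\ast$. By \eqref{eq:mate} and cyclicity,
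$$\Nat(\sigma^\ast\Omega\pi_\ast,F')=\Nat(\id,G'F')=\Tr(G'F')[-d]=\Tr(F'G')[-d].$$
The element of $\Nat(\Omega,\sigma_\ast\sigma^\ast\pi_\ast\pi^\ast)$ which corresponds to $\nu$ is $c_\sigma$ followed by the unit $\id\to\pi_\ast\pi^\ast$. So, by the definition of $c_\sigma$, $\nu$ corresponds to $\eta'_\ast\omega_\cB$.

We now compute $\eta'$. Let $\partial:\id\to iu[1]$ be the boundary map of the Koszul resolution $iu\to iu\to\id$. We claim that, under \eqref{eq:FF} and up to sign,
\begin{equation}\label{eq:etaprime}
\eta'=(i\eta u)\circ\partial.
\end{equation}
Let $y=\sigma_\ast V$ and $y'=\sigma_\ast V'$; we omit $u$ from the notation. By \eqref{eq:hom} and the description of $\cC_1$-modules, $\Hom(y,y')$ is the total complex of
\begin{multline*}
\Hom_\cB(GV,GV')\oplus\Hom_\cC(V,V')\too\Hom_\cB(GV,GV')\oplus\Hom_\cC(QV,V'[2])\\
\too\Hom_\cB(GV,GV'[2]).
\end{multline*}
The three terms $\Hom_\cB$ form the subcomplex $\Hom(\pi_\ast\pi^\ast y,y')$. The map between the first two of them is the identity. Cancelling these two leaves
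$$\Hom_\cC(V,V')\too\Hom_\cC(QV,V'[2])\too\Hom_\cC(FGV,V'[2]).$$
The first arrow is the commutator with $t$, followed by the map induced by $Q\to\id[2]$. The second is restriction along $FG\to Q$. The last term, shifted by $[-2]$, is $\Hom(\pi_\ast\pi^\ast y,y')$, identified as in \eqref{eq:FF}. The cofiber sequence $\id[1]\to FG\to Q$ turns this total complex into the Koszul complex computing $\Hom_\cB(V,V')$. It turns the inclusion of the last term into precomposition with $\eta$ and $\partial$. This proves \eqref{eq:etaprime}.

The class $\partial_\ast\omega_\cB\in\Tr(iu)[1-d]=\Tr(ui)[-n]$ is, up to sign, the image of $\omega_\cC$ under the unit $\id\to ui$. Indeed, this reduces to $k[t]$, where $\partial$ sends $dt$ to $1$. By the definition of $\eta$, the class $\eta'_\ast\omega_\cB$ is therefore the image of $\omega_\cB$ under $\id\to GF\to GuiF$. This is the unit of the adjunction $iF\dashv Gu$. So $\nu$ corresponds, up to sign, to the identity of $iF$.
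\end{proof}

\subsection{Second step}
Let $\tA=\Gl(\id\oplus\Omega)$, a smooth category. Its modules are the tuples
$$y=(y_1,\ y_2,\ \alpha:y_1\to y_2,\ \beta:\Omega y_1\to y_2).$$
From now on $L$ refers to this gluing, so $L(x)=(x,x\oplus\Omega x)$. We also write $\alpha:(0,x)\to L(x)$ and $\beta:(0,\Omega x)\to L(x)$ for the two inclusions.

For $\lambda\in\{\pi,\sigma\}$, \S\ref{sub:glue} gives a localization $\widetilde\lambda:\tA\to\Gl(\id\oplus\id)=\cB\otimes\bbP^1$. Inverting $\beta$ and putting $s=\beta^{-1}\alpha$ gives a further localization
$$\widehat\lambda:\tA\too\cB[s],\qquad\widehat\lambda_\ast W=(\lambda_\ast W,\lambda_\ast W,s,c_\lambda).$$
The functor $\widehat\lambda^\ast$ sends both $L(x)$ and $(0,x)$ to $(\lambda^\ast x)[s]$. It sends $\alpha$ to $s$ and $\beta$ to $\lambda^\ast c_\lambda$. Every $y$ is the cone of a map $(0,y_1\oplus\Omega y_1)\to L(y_1)\oplus(0,y_2)$. So, up to signs, $\widehat\lambda^\ast y$ is the cone of
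\begin{equation}\label{eq:matrix}
\begin{pmatrix}s&\lambda^\ast c_\lambda\\ \lambda^\ast\alpha&\lambda^\ast\beta\end{pmatrix}:(\lambda^\ast y_1\oplus\lambda^\ast\Omega y_1)[s]\too(\lambda^\ast y_1\oplus\lambda^\ast y_2)[s].
\end{equation}

Let $\cJ\subset\tA$ be the thick subcategory generated by the objects
$$J(X)=\cone\big(\beta:(0,\Omega\pi_\ast X)\to L(\pi_\ast X)\big),\qquad X\in\cB,$$
and put $\cX=\tA/\cJ$. By Lemma~\ref{lem:invert}, $y$ is $\cJ$-local if and only if $\beta$ induces an equivalence $\pi^!y_1\simeq\pi^\ast y_2$.

Both $\pi^\ast c_\pi\pi_\ast$ and $\sigma^\ast c_\sigma\pi_\ast$ are invertible, the latter by Lemma~\ref{lem:key}. So $\widetilde\pi J(X)$ and $\widetilde\sigma J(X)$ are the objects $X$ and $iFX$ placed at the point $s=\infty$ of $\bbP^1$. In both cases these objects generate the kernel of $\cB\otimes\bbP^1\to\cB[s]$; for $\sigma$ we use that the image of $F_0$ generates $\cC$. Therefore $\hpi$ and $\hsi$ descend to localizations $\cX\to\cB[s]$. The kernel of $\widehat\lambda$ in $\cX$ is generated by the $L(x)$ and $(0,x)$ with $x\in\ker\lambda$.

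Finally, we compose $\hsi$ with the translation of the $s$-line by $1$, keeping the same notation. Thus
$$\hsi_\ast z_0=(\sigma_\ast z,\sigma_\ast z,\id,c_\sigma).$$
The functor $\Lambda=L\pi_!$ has the properties stated in Proposition~\ref{prop:datum}, by \eqref{eq:FF}. It remains to check the four axioms.

\subsection{Verification of the axioms}
{\em Axiom} (K1). Let $\cQ\subset\tA$ be generated by the $L(p)$ and $(0,p)$ with $p\in\iota\cP_1$. The objects $p$ and $\Omega p$ are finite, and $\Hom(p,x)$ is perfect for $x\in\cA$. So the objects of $\cQ$ are bi-finite, by \eqref{eq:hom}. As a gluing of two copies of $\cP_1$ along a bimodule with perfect values, $\cQ$ is smooth and proper.

Both components of $J(X)$ are $\pi_\ast X$, so $\Hom(\cQ,\cJ)=0$. The objects of $\cQ$ are $\cJ$-local, because $\pi^\ast p=0$ and $\pi^\ast\Omega p=\pi^!p$. Hence passing to $\cX$ changes no mapping complex into or out of $\cQ$, and $\ker\hpi=\cQ$.

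\medskip

{\em Axiom} (K2). Apply \eqref{eq:matrix} and Lemma~\ref{lem:key}. For $\lambda=\pi$ and $y=\hsi_\ast W$, the upper right entry is null and the lower right entry is invertible. So
$$\hpi^\ast\hsi_\ast W\simeq(GuW)_0,$$
and the first condition follows from \eqref{eq:right}.

For $\lambda=\sigma$ and $y=\hpi_\ast W$, the upper right entry is invertible and the lower right entry is null. So
$$\hsi^\ast\hpi_\ast W\simeq\big(iF(W/s)\big)[s].$$
If $W\in\cZ^\perp$, then $W/s$ is right orthogonal to $\cB^\fin$. The functor $F$ kills such modules, since it is of trace class and every $\ell\in\cB^\vee$ is co-represented by a finite object.

\medskip

{\em Axiom} (K3). Let $z\in\cB^\fin$, $v=\sigma_\ast z$ and $\widehat v=\hsi_\ast z_0$. Since $\alpha$ is the identity for $\widehat v$, formula \eqref{eq:hom} in $\tA$ reduces to
$$\Hom(\widehat v,y)=\fib\big(\Hom(v,y_1)\to\Hom(\Omega v,y_2)\big),\qquad f\mapsto\beta\,\Omega(f)-\alpha fc_\sigma.$$
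Let $x\in\ker\sigma$. Then $\Hom(x,v)=0$, and so $\Hom(\Omega v,x)=0$ by \eqref{eq:serre}. This gives $\Hom(\widehat v,(0,x))=0$. It also identifies $\Hom(\widehat v,L(x))$ with the fiber of $\Hom(v,x)\to\Hom(\Omega v,\Omega x)$, which vanishes by Lemma~\ref{lem:invert}.

Thus $\Hom(\widehat v,-)$ can be computed in $\cB\otimes\bbP^1$ after applying $\widetilde\sigma$. There $\widehat v$ is supported at $1$ and $\cJ$ at $\infty$, so $\Hom(\widehat v,\cJ)=0$. Hence $\widehat v$ is left orthogonal to $\ker\hsi$ in $\cX$.

\medskip

{\em Axiom} (K4). Put $\cY=\hpi^{-1}(\cZ)$. Let $y$ be a $\cJ$-local module with $\hpi^\ast y\in\langle\cZ\rangle$, right orthogonal to $\ker\hsi\cap\cY$. We must show that $y_1$ and $y_2$ are $\sigma$-local.

For $X\in\cB$ the object $\Lambda X$ is left orthogonal to $\cQ$. So
\begin{equation}\label{eq:under}
\Hom(X,\pi^\ast y_1)=\Hom(\Lambda X,y)=\Hom(X[s],\hpi^\ast y).
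\end{equation}
Hence $\pi^\ast y_1\in\langle\cB^\fin\rangle$. By \eqref{eq:right}, the same holds for $\pi^\ast y_2\simeq\pi^!y_1$. By Lemma~\ref{lem:support}, it now suffices to prove that $\Hom(x,y_1)=0=\Hom(x,y_2)$ for every $x\in\ker\sigma\cap\cA^\fin$.

Put $X=\pi x\in\cB^\fin$. In $\cX$, let $w$ be the composite
$$L(x)\too L(\pi_\ast X)\xrightarrow{\ \beta^{-1}}(0,\Omega\pi_\ast X)\simeq(0,\pi_!X)\xrightarrow{\ \alpha\ }\Lambda X,$$
and let $w':\Lambda X\to L(x)$ be induced by the counit $\pi_!X\to x$. Under $\hpi$, both $w'w$ and $ww'$ become multiplication by $s$ on $X[s]$.

The cone of $w'w$ therefore lies in $\ker\hsi\cap\cY$. So $w'w$ acts invertibly on $\Hom(L(x),y)$. On the other hand $(w'w)^{e+1}=w'(ww')^ew$, and $ww'$ acts on \eqref{eq:under} as $s$, which is locally nilpotent on cohomology. So $w'w$ also acts locally nilpotently, and $\Hom(x,y_1)=\Hom(L(x),y)=0$.

The cone of $\alpha:(0,x)\to L(x)$ lies in $\ker\hsi\cap\cY$ as well. Hence $\Hom(x,y_2)=0$. This proves (K4), and with it Proposition~\ref{prop:datum}.

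\section{Proof of Theorem~\ref{thm:1}}\label{sec:proof1}
\begin{proof}
We prove (i)$\Rightarrow$(iii). Assume first that $M$ is a retract of the motive of a dg category. Take $R$, $m$ and $r$ as in Proposition~\ref{prop:trace}. Put $\cC_0=R\times k$, and extend $m$ and $r$ by zero. By Proposition~\ref{prop:trace} with $g=m$, there is a trace class endofunctor $f$ of $\cC_0$ with $\cU(f)=mr$. Let $f_1$ be the composite $\cC_0\to k\to\cC_0$, where the first functor is the projection and the second picks a generator. Replacing $f$ by $f\oplus f_1\oplus f_1[1]$, we may assume that the image of $f$ generates $\cC_0$.

Put $\cC=\Pi(\cC_0)$. It is Calabi--Yau, and it has a smooth compactification by Examples~\ref{ex:tensor} and \ref{ex:cell}. The augmentation exhibits $\cC_0$ as a retract of $\cC$. Let $F_0$ be the composite
$$\cC\too\cC_0\xrightarrow{\ f\ }\cC_0\too\cC,$$
and apply \S\ref{sec:datum}. Since $\cC_0$ is a retract of $\cB=\cC[t]$, we obtain maps $m_\cB:M\to\cU(\cB)$ and $r_\cB:\cU(\cB)\to M$ with
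$$r_\cB m_\cB=\id,\qquad\cU(iF)\,m_\cB=m_\cB.$$

Let $\cH$ be the smooth and proper category which Theorem~\ref{thm:shell} attaches to the Kato datum of Proposition~\ref{prop:datum}. Let $\mu:M\to\cU(\cS)$ be induced by $\cU(\Lambda)m_\cB$. By Proposition~\ref{prop:datum}, $\cU(a)\mu$ and $\cU(b)\mu$ are both homotopic to the composite
$$M\xrightarrow{m_\cB}\cU(\cB)\too\cU(\cB[s])\too\cU(\cT).$$
Since $\cU$ preserves the pullback of \eqref{eq:H}, the pair $(\mu,\mu)$ lifts to a map $M\to\cU(\cH)$.

Evaluation at $s=1$ kills $\cZ$, and so defines a functor $\ev:\cT\to\cB$. Put $h=bp_1:\cH\to\cT$. Then
\begin{equation}\label{eq:retraction}
r_\cB\circ\cU(\ev\circ h):\cU(\cH)\too M
\end{equation}
is a retraction of the map just constructed. So $M$ is a direct summand of $\cU(\cH)$.

Now let $M$ be any compact motive. By Proposition~\ref{prop:retract} and the above, $M[n]$ is a summand of $\cU(\cH)$ for some $n\geq0$ and some smooth and proper $\cH$. The motive $\one[1]$ is a retract of $\cU(k[t^{\pm1}])$, so it is a summand of $\cU(\cH_1)$ with $\cH_1$ smooth and proper. Dually, $\one[-1]$ is a summand of $\cU(\cH_1^\op)$. Hence $M$ is a summand of $\cU(\cH\otimes(\cH_1^\op)^{\otimes n})$.
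\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fred}]
The trace class data give natural maps
$$\phi:\bbR\Hom(N,-)\to\bbR\Hom(\one,N'\otimes-),\qquad\psi:\bbR\Hom(\one,N'\otimes-)\to\bbR\Hom(N,-),$$
with $\psi\phi=f^\ast$. The cone of $\id-f$ co-represents $\fib(\id-\psi\phi)\simeq\fib(\id-\phi\psi)$. The latter functor preserves colimits, since $\one$ is compact. So the cone is compact, and Theorem~\ref{thm:1} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:chow}]
The functor is symmetric monoidal and fully faithful by the facts recalled after \eqref{eq:corep}. It is essentially surjective by Theorem~\ref{thm:1}. If $M$ is a summand of $\cU(\cH^\op)$, then $\bbR\Hom(M,\cU(-))$ is a summand of $K(\cH\otimes-)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:2}}
\begin{proof}
By Theorem~\ref{thm:1}, $M$ is a retract of the motive of a dg category. So the first part of \S\ref{sec:proof1} applies to it. We keep the notations $\cB$, $\cH$, $h$, $\ev$ and $r_\cB$ from there, while $\cC$ now denotes the category in Theorem~\ref{thm:2}.

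By Proposition~\ref{prop:trace}, $gr_\cB$ is induced by a functor $f':\cB\to\cC$. Put
$$F=f'\circ\ev\circ h:\cH\too\cC.$$
By \eqref{eq:retraction}, $g$ factors through $\cU(F)$. The functor $F$ is of trace class, because $\cH$ is smooth and proper. Since $h$ is a localization and $\ev^\ast\ev_\ast\simeq\id\oplus\id[1]$, we have
$$F^\ast F_\ast\simeq f'^\ast f'_\ast\oplus f'^\ast f'_\ast[1].$$
This perfect bimodule has class zero, so it lifts.

Apply \S\ref{sub:theta} to $F$ with $E=0$. The resulting category $\cP'=\Gl(\overline N)$ is smooth and proper, and \eqref{eq:sigma} is a localization $\cP'\to\cC$. Both $F$ and $\cP\to\cC$ factor through it.
\end{proof}

\section{Proof of Theorem~\ref{thm:3}}
\begin{proof}
If $\cP\to\cB$ is a smooth compactification, the diagonal of $\cB$ is the image of the diagonal of $\cP$. So we may take $M=\cU(\cP)$.

For the converse, we first show that $\cC:=\cB[t^{\pm1}]$ has a smooth compactification, using Mather's mapping torus trick \cite{Mather}. We may assume that $\cB$ is a retract of a finite cell dg algebra $R$. Let $e$ be the composite $R\to\cB\to R$. The diagonal bimodule of $R$ is a finite extension of shifted free bimodules, and hence so is $e^\ast$. By Examples~\ref{ex:tensor} and \ref{ex:cell}, $T_R(e^\ast)$ has a smooth compactification.

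The modules over $T_R(e^\ast)$ are the pairs $(V,V\to e_\ast V)$. Those for which the map is invertible form the right orthogonal of one compact object. They are the fixed points of $e_\ast$. Exchanging the two factors of $e$ identifies them with the fixed points of the identity of $\cD(\cB)$, \ie with the $\cC$-modules. So $\cC$ is a localization of $T_R(e^\ast)$, as required.

Now assume that the class of the diagonal of $\cB$ factors through $\cU(\cB^\op)\otimes M$. By duality it is the image of $\one\to M^\vee\otimes M$ under maps $M^\vee\to\cU(\cB^\op)$ and $M\to\cU(\cB)$. Let $i:\cB\to\cC$ be the canonical functor. Apply Theorem~\ref{thm:2} first to $\cC$ and then to $\cC^\op$. We obtain a smooth compactification $\cP\to\cC$ such that $M\to\cU(\cC)$ lifts to $\cU(\cP)$ and $M^\vee\to\cU(\cC^\op)$ lifts to $\cU(\cP^\op)$. The bimodule $i^\ast i_\ast$ is the image of the diagonal of $\cB$, so it lifts.

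The endomorphism $t-1$ of $i_\ast$ is adjoint to a map $i^\ast i_\ast\to\id$; let $N$ be its cone. A module over $\cC\{N\}$ is a $\cB$-module with an automorphism $t$ and a null-homotopy of $t-1$. Hence $\cC\{N\}\simeq\cB$, and Lemma~\ref{lem:comp} provides a smooth compactification of $\cB$.
\end{proof}

\end{document}
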